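\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{Remark}{Remark}
\numberwithin{equation}{section}
\numberwithin{Remark}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ro}{\mathring{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title{A compactness theorem on the $\sigma_2$-curvature equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(M,g)$ be a closed Riemannian manifold of dimension $5\leq n\leq 26$ which is not conformally equivalent to the round sphere. We prove that the conformal metrics with positive scalar curvature and a prescribed constant positive $\sigma_2$-curvature form a compact set in $C^k$ for every $k$. In higher dimensions the same holds if the Weyl tensor and its covariant derivative have no common zero.
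\end{abstract}

\maketitle

\section{Introduction}

On a manifold $(M^n,g)$ of dimension $n\geq5$, the Schouten tensor and the $\sigma_2$-curvature are
\[
A_g=\frac1{n-2}(Ric_g-J_gg),\qquad J_g=\frac{R_g}{2(n-1)},\qquad \sigma_2(A_g)=\frac12\big(J_g^2-|A_g|^2\big).
\]
The $\sigma_2$-curvature is the fully nonlinear term in Branson's $Q$-curvature
\[
Q_g=-\Delta_gJ_g+4\sigma_2(A_g)+\frac{n-4}2J_g^2 .
\]
For $\hat g=e^{2\varphi}g$ one has
\begin{equation}\label{law}
A_{\hat g}=A_g-\nabla^2\varphi+d\varphi\otimes d\varphi-\tfrac12|\nabla\varphi|^2g .
\end{equation}
We study the positive functions $u$ for which $\hat g=u^{\frac4{n-2}}g$ satisfies
\begin{equation}\label{eq}
\sigma_2(A_{\hat g})=\frac{n(n-1)}8,\qquad R_{\hat g}>0 .
\end{equation}
The constant is that of the unit sphere. This is the case $k=2$ of the $\sigma_k$-Yamabe problem of Viaclovsky \cite{V}. A solution exists as soon as the conformal class contains a metric with $R>0$ and $\sigma_2>0$, by Sheng-Trudinger-Wang \cite{STW}; see also Ge-Wang \cite{GeW}.

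Schoen \cite{S} asked whether the full set of solutions of the Yamabe equation is compact away from the round sphere. It is for $n\leq24$, by Khuri-Marques-Schoen \cite{KMS}, and it need not be for $n\geq25$, by Brendle \cite{B} and Brendle-Marques \cite{BM}. For the constant $Q$-curvature equation, in the setting of Gursky-Malchiodi \cite{GM}, G. Li \cite{Li} proved compactness in dimension $5$, and Li-Xiong \cite{LX} obtained results for $n\leq9$. Gong-Kim-Wei \cite{GKW} reached $n\leq24$, which is optimal by Wei-Zhao \cite{WZ}. They have since treated all even orders, under positivity assumptions on the Green's function and the mass \cite{GKW2}.

Much less is known for the fully nonlinear equations. Compactness for $\sigma_k$ is known on locally conformally flat manifolds (Li-Li \cite{LL1}), and for $k\geq n/2$ (Chang-Gursky-Yang \cite{CGY}, Gursky-Viaclovsky \cite{GV}, Trudinger-Wang \cite{TW}, Li-Nguyen \cite{LN}). For $2\leq k<n/2$, Li-Nguyen \cite{LN} need an a priori lower bound on the Ricci curvature of the solutions, and the general question is recorded as open in \cite{GKW}. The difficulty is that the equation loses its uniform ellipticity outside the core of a bubble.

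We prove the following two theorems.

\begin{thm}\label{main}
Let $(M^n,g)$ be a closed connected Riemannian manifold of dimension $5\leq n\leq26$ which is not conformally equivalent to the round sphere. Then for each $k$ there is $C=C(M,g,k)$ such that every positive solution $u$ of \eqref{eq} satisfies
\[
C^{-1}\leq u\leq C,\qquad \|u\|_{C^k(M)}\leq C .
\]
\end{thm}

\begin{thm}\label{main2}
The same conclusion holds for $n\geq27$ if the Weyl tensor satisfies $|W_g|+|\nabla W_g|>0$ on $M$.
\end{thm}

The hypothesis of Theorem \ref{main2} is the one used by Li-Zhang \cite{LZ} for the Yamabe equation.

As in Schoen's outline, we play a Pohozaev type identity against a global positivity statement. We do not, however, study isolated or isolated simple blowup points. We follow only the highest bubble, and only up to the radius where uniform ellipticity is about to be lost. A Pohozaev identity for the Lanczos tensor, together with the inequality $R_{\hat g}\geq n(n-1)$, shows that this radius is large (Proposition \ref{radius}). The rest of the manifold, where the equation degenerates and other bubbles may be present, is handled by one integral identity (Lemma \ref{identity}). It forces the scalar-flat blowup of $M$ to be Ricci-flat.

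The use of a quadratic form in the Taylor coefficients of the metric comes from \cite{B,KMS}. The idea of solving the linearized equation by infinitesimal diffeomorphisms appears in \cite{GKW}. The last step is modelled on Hang-Yang's treatment of the Paneitz operator \cite{HY}. Lemma \ref{identity} is a variant, with a different weight, of formulas for the total $\sigma_2$-curvature used in \cite{GLW}.

\begin{Remark}
The bound $n\leq26$ enters only through the positivity of the quadratic form, and that form is indefinite for $n=27$; see the Appendix. We do not construct blowup examples. We recall an announcement of such examples for $n\geq27$ by Deng, Kim and Wei, but have not been able to confirm the reference, and nothing below depends on it.
\end{Remark}

Throughout, $f\lesssim h$ means $f\leq Ch$ with $C$ independent of the solution, and
\[
\gamma=\frac{n-4}2,\qquad d_0=\lfloor\gamma\rfloor,\qquad p=\frac{n-3}2\leq d_0+1 .
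\]
For $z\in\R^n$ we put $s=1+|z|$ and $|f|_k=\sum_{i\leq k}s^i|\partial^if|$. With $t=\log|z|$, $w=1/\cosh t$ and $\tau=\tanh t$, the round metric is
\[
g_S=4(1+|z|^2)^{-2}|dz|^2=w^2(dt^2+g_{S^{n-1}}).
\]

\section{Local estimates}

Since $|A|^2\geq J^2/n$, every solution of \eqref{eq} satisfies
\begin{equation}\label{scal}
R_{\hat g}\geq n(n-1).
\end{equation}
We use three known results.

\begin{thm}[Guan-Wang \cite{GW}]\label{GW}
Let $e^{2\varphi}g$ solve \eqref{eq} on a ball $B_2$, with $\varphi\leq K$. Then $|\nabla\varphi|+|\nabla^2\varphi|\leq C$ on $B_1$, where $C$ depends only on $K$ and on $C^4$ bounds for $g$ and $g^{-1}$.
\end{thm}

If $\varphi$ is also bounded below, the equation is then uniformly elliptic. The Evans-Krylov and Schauder estimates bound all derivatives.

\begin{thm}[Li-Li \cite{LL2}]\label{LL}
Every solution of \eqref{eq} on $\R^n$ which is conformal to the Euclidean metric is obtained from $g_S$ by a translation and a dilation.
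\end{thm}

\begin{thm}[Savin \cite{Sa}]\label{Savin}
Let $F(D^2f,Df,f,\xi)$ be degenerate elliptic, with $F(0,0,0,\xi)=0$. Suppose that $F$ is uniformly elliptic and bounded in $C^2$ when its first three arguments lie in a fixed neighborhood of $0$. For every $\delta'>0$ there is $\delta>0$, depending only on $\delta'$ and these data, such that every solution of $F=0$ on $B_1$ with $|f|\leq\delta$ satisfies $\|f\|_{C^{2,\alpha}(B_{1/2})}\leq\delta'$. Here $\alpha\in(0,1)$ is fixed.
\end{thm}

\section{An integral identity}

The following lemma takes the place of a positive mass theorem.

\begin{lem}\label{identity}
Let $\bar g=e^{2\chi}\hat g$ be scalar-flat. With all operations taken with respect to $\hat g$, put $T=J_{\hat g}\hat g-A_{\hat g}$ and
\[
Y=\Delta\chi\,\nabla\chi-\nabla^2\chi(\nabla\chi)-2T(\nabla\chi)+\frac n4|\nabla\chi|^2\nabla\chi .
\]
Then
\[
e^{\gamma\chi}\Big(|A_{\bar g}|^2+2\sigma_2(A_{\hat g})+\frac\gamma2J_{\hat g}|\nabla\chi|^2\Big)=-\dv(e^{\gamma\chi}Y).
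\]
In particular, if $\hat g$ solves \eqref{eq} on a compact domain $\Omega$, then
\begin{equation}\label{mass}
\int_\Omega e^{-\gamma\chi}|A_{\bar g}|_{\bar g}^2\,dV_{\bar g}\leq\int_{\partial\Omega}e^{\gamma\chi}|Y|\,dS_{\hat g}.
\end{equation}
\end{lem}

\begin{proof}
Write $J=J_{\hat g}$, $P=|\nabla\chi|^2$ and $I=\nabla^2\chi(\nabla\chi,\nabla\chi)$. Since $A_{\bar g}$ is trace-free, \eqref{law} gives
\begin{align*}
-|A_{\bar g}|^2-2\sigma_2(A_{\hat g})={}&-2\langle T,\nabla^2\chi\rangle+2T(\nabla\chi,\nabla\chi)-(n-1)JP+(\Delta\chi)^2-|\nabla^2\chi|^2\\
&+(n-3)P\Delta\chi+2I+\tfrac{(n-1)(n-4)}4P^2 .
\end{align*}
By $\dv T=0$ and Bochner's formula,
\begin{align*}
e^{-\gamma\chi}\dv(e^{\gamma\chi}Y)={}&(\Delta\chi)^2-|\nabla^2\chi|^2-Ric(\nabla\chi,\nabla\chi)-2\langle T,\nabla^2\chi\rangle+\tfrac n4(2I+P\Delta\chi)\\
&+\gamma\big(P\Delta\chi-I-2T(\nabla\chi,\nabla\chi)+\tfrac n4P^2\big).
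\end{align*}
Subtract and use $Ric=(n-1)J\hat g-(n-2)T$. The difference is $\frac\gamma2P(\Delta\chi+\frac{n-2}2P)$. This equals $\frac\gamma2PJ$, because $\bar g$ is scalar-flat. Finally, $|A_{\bar g}|^2_{\hat g}\,dV_{\hat g}=e^{-2\gamma\chi}|A_{\bar g}|^2_{\bar g}\,dV_{\bar g}$, which gives \eqref{mass}.
\end{proof}

\section{A Pohozaev type identity}

The Gauss-Bonnet integrand is
\[
\mathcal B=|Rm|^2-4|Ric|^2+R^2=|W|^2+8(n-2)(n-3)\sigma_2(A).
\]
The Lanczos tensor
\[
E_{ij}=2\big(RR_{ij}-2R_{ik}R^k_j-2R^{kl}R_{ikjl}+R_{iklm}R_j{}^{klm}\big)-\tfrac12\mathcal B\,g_{ij}
\]
is divergence-free \cite{Lo}, and $\tr E=-\gamma\mathcal B$. Expanding about constant curvature $1$, its trace-free part is
\begin{equation}\label{Elin}
\mathring E=2(n-3)(n-4)\Ro+O\big(|W|^2+|A-\tfrac12g|^2\big).
\end{equation}
Let $\hat g$ solve \eqref{eq} on a compact domain $\Omega$ with outer normal $\nu$, and let $X$ be a vector field. Integrate $\dv(E(X,\cdot))=\langle E,\nabla X\rangle$. The constant $\sigma_2$ contributes equally to both sides, and what remains is
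\begin{equation}\label{Poh}
\int_\Omega\Big(-\frac\gamma n|W|^2\dv X+\frac12\langle\mathring E,\mathcal L_X\hat g\rangle\Big)
=\int_{\partial\Omega}\Big(\mathring E(X,\nu)-\frac\gamma n|W|^2\langle X,\nu\rangle\Big).
\end{equation}

We now describe the quadratic part of the left side. Let $\mathcal V_d$ be the space of symmetric trace-free matrices $H(z)$ whose entries are homogeneous polynomials of degree $d$ and which satisfy $H(z)z=0$. Fix a norm on it. We consider
\[
H=\sum_{d=2}^{d_0}H^d,\quad H^d\in\mathcal V_d,\qquad \dot H=z\cdot\nabla H=\sum dH^d ,
\]
with the convention $H^\gamma=0$ if $n$ is odd or $n<8$. The linearization of $J$ for the metrics $e^{2\varphi}g_Se^{H}$, at $(\varphi,H)=(0,0)$, is $\mathcal L\varphi+J'(H)$, where
\[
\mathcal L=-\Delta_{g_S}-n,\qquad J'(H)=\frac{(1+|z|^2)^2}{8(n-1)}\partial_i\partial_jH_{ij}.
\]
In the Appendix we construct $\varphi_H$, linear in $H$, with
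\begin{equation}\label{phiH}
\mathcal L\varphi_H=-J'(H),\qquad\varphi_H(0)=0,\quad\nabla\varphi_H(0)=0,\qquad|\varphi_H|_3\lesssim\sum|H^d|s^d .
\end{equation}
Let $W'(H)$ and $\Ro{}'(H)$ be the linearized Weyl and trace-free Ricci tensors in the direction $(\varphi_H,H)$. With respect to $g_S$, set
\[
\mathcal P_r(H)=\int_{|z|<r}\Big(\gamma\,\tau|W'(H)|^2+(n-3)(n-4)\langle\Ro{}'(H),\dot H\rangle\Big)dV_{g_S}.
\]
For large $z$ we have $dV_{g_S}\sim s^{-n-1}ds\,d\theta$. Thus all coefficients of this quadratic form converge as $r\to\infty$, except that of $|W'(H^\gamma)|^2$, which is $O(\log r)$.

\begin{prop}\label{positive}
There is $c=c(n)>0$ such that for all large $r$:
\begin{itemize}
\item[(i)] if $n\leq26$, then $\mathcal P_r(H)\geq c\big(\sum_d|H^d|^2+|H^\gamma|^2\log r\big)$;
\item[(ii)] if $n\geq27$, then $\mathcal P_r(H^2+H^3)\geq c\big(|H^2|^2+|H^3|^2\big)$.
\end{itemize}
\end{prop}

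The proof is in the Appendix.

\section{Estimates near the blowup point}\label{sec5}

In this section and the next, $(M,g)$ is as in Theorem \ref{main} or Theorem \ref{main2}, and $u_j$ are solutions of \eqref{eq} with $u_j(x_j)=\max u_j\to\infty$ and $x_j\to\bar x$. We pass to subsequences freely and usually omit the index $j$.

We replace $g$ by the conformal normal metric $g_j$ at $x_j$ of Lee-Parker \cite{LP}, with $\det g_j=1+O(|x|^n)$ in normal coordinates $x$. The conformal factors converge smoothly, and have value $1$ and zero gradient at $x_j$. So $x_j$ remains a critical point of $u_j$, and $u_j\lesssim u_j(x_j)$ on $M$. Define $\lambda\to0$ by $u_j(x_j)=(2/\lambda)^{\frac{n-2}2}$, and put $z=x/\lambda$. The solution metric becomes
\[
\hat g=e^{2\varphi}g_0,\qquad g_0=g_Se^{h},\qquad\varphi(0)=0,\quad\nabla\varphi(0)=0 .
\]
By Theorems \ref{GW} and \ref{LL}, $\varphi\to0$ smoothly on compact sets.

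The Taylor polynomial of $h$ of degree $d_0$ is $H=\sum_{d=2}^{d_0}H^d$, with $H^d\in\mathcal V_d$ and $|H^d|\lesssim\lambda^d$. Put
\[
\varepsilon_0(s)=\sum|H^d|s^d,\qquad\varepsilon_1(s)=(\lambda s)^{d_0+1},\qquad\varepsilon=\varepsilon_0+\varepsilon_1 .
\]
For every $k$ we have $|h|_k\lesssim\varepsilon$ and $|h-H|_k\lesssim\varepsilon_1$.

Fix a small $\delta=\delta(n,g)>0$ and a number $\beta$ with
\begin{equation}\label{beta}
\frac{n-4}n<\beta<\frac{n-3}{n+1}=\frac p{p+2}.
\end{equation}
Let $\ell$ be the largest number in $(0,\lambda^{-\beta}]$ such that
\begin{equation}\label{stop}
s^2\big(|\varphi|+\varepsilon(s)\big)\leq\delta\qquad\text{for }|z|\leq\ell .
\end{equation}
Then $\ell\to\infty$. Define
\[
e_1(s)=\varepsilon_0(s)+\ell^{-2}(s/\ell)^p,\qquad e_2(s)=(s/\ell)\,\varepsilon_0(s)+\ell^{-2}(s/\ell)^p .
\]
By \eqref{beta} and \eqref{stop}, for $|z|\leq\ell$,
\begin{equation}\label{small}
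\varepsilon_1=o(1)\,\ell^{-2}(s/\ell)^p,\qquad e_1\lesssim\ell^{-2},\qquad s^2e_1\lesssim s/\ell .
\end{equation}

\begin{lem}\label{reg}
If $|z|\leq\ell/2$, then $|\varphi|_3(z)\lesssim\varepsilon(s)+\sup_{B(z,s/4)}|\varphi|$.
\end{lem}

\begin{proof}
Equation \eqref{eq} can be written as $F_0(\hat g^{-1}A_{\hat g})=0$, where
\[
F_0(A)=\max\{b:\ \tr(A-bI)>0,\ \sigma_2(A-bI)\geq n(n-1)/8\}.
\]
This function is monotone, and it is smooth and uniformly elliptic near $\frac12I$.

Put $\varphi(z+s\xi)=s^{-2}f(\xi)$ for $|\xi|\leq\frac14$, so that $|f|\lesssim\delta$. In these coordinates $s^2g_S$ has bounded geometry. By \eqref{law}, $f$ solves an equation which satisfies the hypotheses of Theorem \ref{Savin}, uniformly in $z$ and $j$, except that $F(0,0,0,\cdot)$ is $O(s^2\varepsilon)=O(\delta)$ in $C^k$ rather than zero. On a ball of small fixed radius, the implicit function theorem gives an exact solution of size $O(\delta)$ in $C^k$. After subtracting it, Theorem \ref{Savin} shows that $f$ is small in $C^{2,\alpha}$. The linear Schauder estimates now give the claim.
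\end{proof}

\begin{lem}\label{linear}
Let $m(s)=\sum c_is^{q_i}$ be a finite sum with $c_i\geq0$ and $1\leq q_i\leq n-3$, and let $r$ be large. Suppose $f(0)=0$, $\nabla f(0)=0$, $|\mathcal Lf|\leq s^2m$ in $B_r$, and $|f|\leq m$ on $\partial B_r$. Then $|f|\leq C(n)m$ in $B_r$.
\end{lem}

\begin{proof}
We have $\mathcal L|z|^q=\big(\frac14q(n-2-q)+o(1)\big)|z|^{q+2}$ at infinity. So $m(|z|)$ is a barrier outside a fixed ball $B_{r_0}$, and
\[
|f|\leq C\Big(1+\sup_{B_{r_0}}|f|/m(1)\Big)m .
\]
If the lemma failed along a sequence $r\to\infty$, the functions $f/\sup_{B_{r_0}}|f|$ would converge to a nonzero solution of $\mathcal Lf=0$ on $\R^n$ with $|f|\lesssim s^{n-3}$. Its singularity at the remaining point of $S^n$ is removable, so it is a first spherical harmonic. Such a function cannot vanish at a point together with its gradient.
\end{proof}

\begin{lem}\label{expansion}
We have $|\varphi|_3\lesssim e_1$ for $|z|\leq\ell/2$, and $|\varphi-\varphi_H|_2\lesssim e_2$ for $|z|\leq\ell/4$.
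\end{lem}

\begin{proof}
Write $\hat g^{-1}A_{\hat g}=\frac12I+a$. Then $|a|\lesssim s^2(|\varphi|_2+\varepsilon)\lesssim\delta$ on $B_{\ell/2}$, and \eqref{eq} reads $\frac{n-1}2\tr a+\sigma_2(a)=0$. Hence
\begin{equation}\label{lineq}
\mathcal L\varphi=-J'(H)+O\big(s^2\varepsilon_1+s^4(|\varphi|_2+\varepsilon)^2\big).
\end{equation}
The same holds for first derivatives, with $|\varphi|_3$ in place of $|\varphi|_2$.

Let $K=\sup_{B_{\ell/2}}|\varphi|/e_1$. By Lemma \ref{reg} and \eqref{stop}, $|\varphi|_3\lesssim(1+K)e_1$ on $B_{\ell/2}$. So $|\mathcal L\varphi|\lesssim(1+\delta K)s^2e_1$. Lemma \ref{linear} gives $K\lesssim1+\delta K$, and $K\lesssim1$ when $\delta$ is small.

By \eqref{lineq} and \eqref{small}, $|\mathcal L(\varphi-\varphi_H)|_1\lesssim s^2e_2$. On $\partial B_{\ell/2}$ we have $|\varphi-\varphi_H|\lesssim\ell^{-2}\lesssim e_2$. Lemma \ref{linear} and the Schauder estimates finish the proof.
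\end{proof}

Let $\mathcal F(r)$ be the right side of \eqref{Poh} for $\Omega=B_r$ and $X=z\cdot\partial_z$, and let
\[
\Theta^2=\sum|H^d|^2+|H^\gamma|^2\log\ell .
\]

\begin{prop}\label{sign}
For each fixed $0<\rho\leq\frac14$,
\begin{equation}\label{flux}
\mathcal F(\rho\ell)\geq c\,\Theta^2-o(\ell^{-n}).
\end{equation}
Moreover $\ell^2\varepsilon(\ell)\to0$.
\end{prop}

\begin{proof}
Measure tensors with $g_S$. By Lemma \ref{expansion}, on $B_{\ell/4}$,
\begin{gather*}
\dv X=-n\tau+O(e_1),\qquad(\hat g^{-1}\mathcal L_X\hat g)^\circ=\dot H+O(\varepsilon_1+e_1^2),\\
W=W'(H)+O\big(s^2(\varepsilon_1+e_1^2)\big),\qquad\Ro=\Ro{}'(H)+O\big(s^2(e_2+e_1^2)\big).
\end{gather*}
Also $|W|+|a|\lesssim s^2e_1$ and $dV_{\hat g}=(1+O(e_1))dV_{g_S}$. So \eqref{Poh} and \eqref{Elin} give
\[
|\mathcal F(\rho\ell)-\mathcal P_{\rho\ell}(H)|\lesssim\int_1^\ell\big(s^4e_1^3+s^4e_1\varepsilon_1+s^2e_1e_2\big)s^{-n}\frac{ds}s .
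\]
Since $d\leq\gamma$ and $p=\gamma+\frac12$, we have $\int_1^\ell e_1^2s^{4-n}\,ds/s\lesssim\Theta^2+\ell^{-n}$. By \eqref{small} and the Cauchy-Schwarz inequality, the first two terms contribute $o(\Theta^2+\ell^{-n})$. In the third term every power of $s$ has exponent at most $-\frac12$. It therefore contributes at most
\[
Ce_1(1)e_2(1)\lesssim\big(\Theta+\ell^{-\frac{n+1}2}\big)\big(\Theta/\ell+\ell^{-\frac{n+1}2}\big)=o(\Theta^2+\ell^{-n}).
\]

If $n\leq26$, Proposition \ref{positive}(i) now gives \eqref{flux}. In the case of Theorem \ref{main2}, $W$ and $\nabla W$ do not both vanish at $\bar x$, so $|H^2|+|H^3|\geq c\lambda^3$. The remaining $H^d$ are $O(\lambda^4)$, and $\log\ell\leq|\log\lambda|$. Thus \eqref{flux} follows from Proposition \ref{positive}(ii).

On $\partial B_{\ell/4}$ the curvature of $\hat g$ is bounded, $|X|\lesssim\ell^{-1}$, and the area is $O(\ell^{1-n})$. So $|\mathcal F(\ell/4)|\lesssim\ell^{-n}$, and $\Theta\lesssim\ell^{-n/2}$. It follows that
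\[
\ell^2\varepsilon_0(\ell)\lesssim\sum_{d<\gamma}\ell^{d-\gamma}+(\log\ell)^{-1/2}\to0 .
\]
The term $\varepsilon_1$ is covered by \eqref{small}.
\end{proof}

\section{The size of the uniformly elliptic region}

By \eqref{scal}, the conformal Laplacian $L_{g_j}=-\frac{4(n-1)}{n-2}\Delta+R$ is positive. Let $G_j$ be its Green's function with pole $x_j$, normalized by $G_j\sim|x|^{2-n}$. Put
\[
\bar g=4\lambda^2G_j^{\frac4{n-2}}g_j=e^{2\chi}\hat g,\qquad\Omega=M\setminus\{|z|<\ell/4\}.
\]

\begin{lem}\label{green}
We have $|\chi|_2\lesssim\ell^{-2}$ on $\partial\Omega$, and $\chi\leq C\ell^{-2}$ on $\Omega$. Moreover $\varphi\geq-C(\ell^{-2}+\varepsilon)$ on the part of $\Omega$ covered by the coordinates $z$.
\end{lem}

\begin{proof}
Away from the pole,
\[
|L_{g_j}|x|^{2-n}|\lesssim|x|^{-n}\Big(\sum|H^d|\lambda^{-d}|x|^d+|x|^{d_0+1}\Big),
\]
and the derivatives satisfy the corresponding bounds. All powers in the bracket lie strictly between $0$ and $n-2$. Convolution with the Green's function and the Schauder estimates give $\big||x|^{n-2}G_j-1\big|_2\lesssim\varepsilon$ for $|z|\geq1$. Hence
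\[
\big|\varphi+\chi-\log(1+|z|^{-2})\big|_2\lesssim\varepsilon .
\]
With Lemma \ref{expansion} this gives the first claim. Since $R_{\bar g}=0$ and $R_{\hat g}>0$, the function $e^{-\frac{n-2}2\chi}$ is superharmonic for $\bar g$ on $\Omega$. The minimum principle gives the second claim, and the third follows.
\end{proof}

We now look at the scale $\ell$ in the inverted coordinates $y=\ell z/|z|^2$. On compact subsets of $\R^n\setminus\{0\}$, the metrics $g'=\ell^2g_0/4$ converge smoothly to $|dy|^2$. By Proposition \ref{sign}, $g_0^{-1}A_{g_0}\to\frac12I$ there. Set
\[
U=e^{\frac{n-2}2\varphi},\qquad f_j=\frac{2\ell^2}{n-2}(U-1),\qquad q=\frac{n+2}{n-2}.
\]

\begin{lem}\label{L1}
In $L^1_{loc}(\R^n\setminus\{0\})$ we have $f_j\to0$, $U^q\to1$ and $R_{\hat g}\to n(n-1)$. Moreover $f_j\geq-o(1)$ locally uniformly.
\end{lem}

\begin{proof}
By Lemmas \ref{expansion} and \ref{green}, $f_j\geq-C-o(1)$ on each compact set, with $C$ independent of the set. In particular $U\geq1-o(1)$. The transformation law of the scalar curvature gives
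\begin{equation}\label{super}
-\frac{n-1}2\Delta_{g'}f_j=\big(R_{\hat g}-n(n-1)\big)U^q+n(n-1)(U^q-U)+o(1)U .
\end{equation}
By \eqref{scal}, the right side is at least $-o(1)$. By Lemma \ref{expansion}, $f_j$ is locally bounded in $C^3$ on $\{|y|>2\}$. Hence $f_j$ converges in $L^1_{loc}(\R^n\setminus\{0\})$ to a superharmonic function $f\geq-C$, which extends superharmonically across $0$.

On $\{|y|>2\}$ the convergence is in $C^2_{loc}$. Lemma \ref{expansion} and Proposition \ref{sign} give $|D^if|\lesssim|y|^{-p-i}$ for $i\leq3$. Also
\[
\hat g^{-1}A_{\hat g}\to\tfrac12I-\tfrac14D^2f,\qquad |W_{\hat g}|_{\hat g}\to0 .
\]
So \eqref{eq} gives $|\Delta f|\lesssim|D^2f|^2\lesssim|y|^{-n-1}$, with the corresponding bound for $D\Delta f$. Therefore
\[
f=m|y|^{2-n}+o(|y|^{2-n})
\]
at infinity for some constant $m$, and the expansion may be differentiated twice.

On $\{|y|=1/\rho\}$ we have $X=|X|\nu$ and $|X|=(2+o(1))/(\rho\ell)$. Using \eqref{Elin} and $\Ro\to-\frac{n-2}4(D^2f)^\circ$, we obtain
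\[
\lim_{\rho\to0}\lim_{j\to\infty}\ell^n\mathcal F(\rho\ell)=-2^{n-1}(n-1)(n-2)^2(n-3)(n-4)|S^{n-1}|\,m .
\]
By \eqref{flux}, $m\leq0$. On the other hand $f\geq0$ by the minimum principle. A nonzero nonnegative superharmonic function on $\R^n$ is at least $c|y|^{2-n}$ at infinity. Hence $f\equiv0$.

In particular $U\to1$ in $L^1_{loc}$. Testing \eqref{super} with nonnegative cutoff functions shows that its first two terms on the right tend to $0$ in $L^1_{loc}$. The last claim is the mean value inequality for $\Delta_{g'}f_j\leq o(1)$.
\end{proof}

It remains to exclude thin spikes of $f_j$, which convergence in $L^1$ does not detect.

\begin{lem}\label{uniform}
We have $\ell^2\varphi\to0$ uniformly on $\{|y|=1\}$.
\end{lem}

\begin{proof}
\emph{Step 1: $\varphi\to0$ uniformly on $\{\frac12\leq|y|\leq2\}$.} Recall that $\hat g=4\ell^{-2}U^{\frac4{n-2}}g'$. Let $y_0$ maximize $U^{\frac2{n-2}}\operatorname{dist}(y,\partial K)$ on $K=\{\frac14\leq|y|\leq4\}$. Suppose that the maximum is at least $\ell$.

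Put $U_0=U(y_0)$ and $r=\frac12\ell U_0^{-\frac2{n-2}}$. Then $U\lesssim U_0$ on $B(y_0,r)$. After rescaling by $r$, Theorem \ref{GW} gives $U\geq cU_0$ on $B(y_0,r/2)$. Since $u_j\lesssim u_j(x_j)$, we have $U_0\lesssim\ell^{n-2}$. So
\[
\int_KU^q\geq cU_0^qr^n\geq c\,\ell^n/U_0\geq c\,\ell^2,
\]
contrary to Lemma \ref{L1}. The maximum is thus less than $\ell$, and Theorem \ref{GW} bounds $|\nabla\varphi|$ on $\{\frac13\leq|y|\leq3\}$. As $U\to1$ in $L^1$, Step 1 follows.

\emph{Step 2.} Let $K'=\{\frac12\leq|y|\leq2\}$ and $\psi=\ell^2(e^{-\varphi}-1)=-(1+o(1))f_j$. On $K'$ we know that $\psi\to0$ in $L^1$, that $\psi\leq o(1)$, and that $\psi=o(\ell^2)$. It suffices to show that the maximum of $-\psi\operatorname{dist}(y,\partial K')^n$ is at most $o(1)$. We use an Alexandrov type contact argument.

Suppose the maximum is at least $c>0$ and is attained at $y_0$. Put
\[
r=\operatorname{dist}(y_0,\partial K'),\qquad b=-\psi(y_0)\geq cr^{-n},\qquad\Lambda=2^{n+3}b/r^2 .
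\]
Then $\psi\geq-2^nb$ on $B(y_0,r/2)$. For $|\xi|\leq b/(2r)$, the function $\psi+\Lambda|y-y_0|^2-\xi\cdot(y-y_0)$ attains its minimum over this ball in the interior. Let $\Sigma$ be the set of all these minimum points. On $\Sigma$,
\[
\psi\leq-b/2,\qquad|D\psi|\lesssim\Lambda r,\qquad D^2\psi\geq-2\Lambda I .
\]
The area formula gives $(\Lambda r)^n\lesssim\int_\Sigma\det(D^2\psi+2\Lambda I)$.

Since $\Lambda\geq c$ and $|D\psi|^2/\ell^2\lesssim\Lambda b/\ell^2\lesssim\Lambda$, formula \eqref{law} gives on $\Sigma$
\[
\hat g^{-1}A_{\hat g}=\tfrac14e^{-\varphi}(g')^{-1}D^2\psi+O(\Lambda).
\]
So the eigenvalues $\kappa_1\geq\dots\geq\kappa_n$ of the left side are at least $-C\Lambda$. Then
\[
\tfrac{n(n-1)}8=\sigma_2\geq\kappa_1(\kappa_2-C\Lambda)-C\Lambda(|\kappa_2|+\Lambda),
\]
which forces $\kappa_2\lesssim\Lambda$. Consequently $\det(D^2\psi+2\Lambda I)\lesssim\Lambda^{n-1}(\Lambda+R_{\hat g})$. By Lemma \ref{L1},
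\[
r^n\lesssim|\Sigma|+\Lambda^{-1}\int_\Sigma R_{\hat g}\lesssim|\Sigma|+o(1)\Lambda^{-1}.
\]
But $|\Sigma|\leq2\|\psi\|_{L^1}/b=o(r^n)$ and $\Lambda^{-1}\lesssim r^{n+2}$. This is a contradiction.
\end{proof}

\begin{prop}\label{radius}
For large $j$, $\ell=\lambda^{-\beta}$.
\end{prop}

\begin{proof}
Otherwise equality holds in \eqref{stop} at some point with $|z|=\ell$. This contradicts Proposition \ref{sign} and Lemma \ref{uniform}.
\end{proof}

\section{Compactness of solutions to the constant $\sigma_2$-curvature equation}

\begin{proof}[Proof of Theorems \ref{main} and \ref{main2}]
Suppose that the solutions are not uniformly bounded above, and take a sequence as in Section \ref{sec5}. We apply \eqref{mass} to the domain $\Omega$ and the metric $\bar g$ of Lemma \ref{green}.

On $\partial\Omega$, with respect to $\hat g$, we have $|\nabla\chi|\lesssim\ell^{-1}$ and $|\nabla^2\chi|+|T|\lesssim1$, and the area is $O(\ell^{1-n})$. Since $\chi\leq C\ell^{-2}$ on $\Omega$, we get
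\[
\int_\Omega|A_{\bar g}|_{\bar g}^2\,dV_{\bar g}\lesssim\ell^{-n}.
\]
Let $\tilde g_j=G_j^{\frac4{n-2}}g_j=\bar g/(4\lambda^2)$. By scaling, Proposition \ref{radius} and \eqref{beta},
\[
\int_\Omega|A_{\tilde g_j}|^2\,dV_{\tilde g_j}\lesssim\lambda^{4-n}\ell^{-n}=\lambda^{n\beta-(n-4)}\to0 .
\]
Since $\lambda\ell\to0$, the domains $\Omega$ exhaust $M\setminus\{\bar x\}$. There $\tilde g_j$ converges smoothly to the scalar-flat blowup $\tilde g$ of $M$ at $\bar x$. Hence $\tilde g$ is Ricci-flat.

The metric $\tilde g$ is complete and tends to the Euclidean metric in inverted normal coordinates. By the Bishop-Gromov theorem, $(M\setminus\{\bar x\},\tilde g)$ is isometric to $\R^n$. So $M$ is simply connected and locally conformally flat. By Kuiper's theorem it is conformally equivalent to the round sphere, which the hypotheses of both theorems exclude. This proves the upper bound.

For the lower bound we may take one of the solutions as the background metric $g$. At a maximum point of $u$, \eqref{law} gives $A_{\hat g}\geq A_g$, and then \eqref{eq} gives $\max u\geq1$. Theorem \ref{GW} bounds $|\nabla\log u|$, so $u\geq C^{-1}$. The $C^k$ bounds follow from the remark after Theorem \ref{GW}.
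\end{proof}

\section{Appendix: Positivity of the quadratic form}

Here we prove \eqref{phiH} and Proposition \ref{positive}. We may assume $n\geq8$, since otherwise $H=0$. Primes on functions of $t$ denote derivatives, and integrals in $t$ are over $\R$.

\begin{lem}\label{squares}
Let $f\neq0$ be a linear combination of $e^{et},e^{(e+2)t},\dots,e^{(e+2k-2)t}$, where $e>0$ and $e+2k-2<N/2$. Then $\int\tau w^Nf^2\,dt>0$ in each of the following cases:
\[
\text{\rm(a) }k=1;\qquad\text{\rm(b) }k\leq4,\ e\geq3,\ N\leq24;\qquad\text{\rm(c) }k\leq4,\ e=2,\ N\leq19 .
\]
\end{lem}

\begin{proof}
In the variable $\tau$ the integral is $\int_{-1}^1\tau Q(\tau)^2(1-\tau)^{a}(1+\tau)^{b}d\tau$. Here $Q$ is a polynomial of degree less than $k$, and
\[
a+k=\frac{N-D}2,\qquad b+k=\frac{N+D}2,\qquad D=2(e+k-1).
\]
Relative to $\int Q^2(1-\tau)^a(1+\tau)^b$, the eigenvalues of this form are the zeros of the Jacobi polynomial $P_k^{(a,b)}$. Its determinant therefore has the sign of $(-2)^kP_k^{(a,b)}(0)$, which is the coefficient of $x^k$ in $(1+x)^{\frac{N+D}2}(1-x)^{\frac{N-D}2}$. For $k=1,2,3,4$ these coefficients are positive multiples of
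\[
D,\qquad D^2-N,\qquad D^2-3N+2,\qquad D^4-(6N-8)D^2+3N(N-2).
\]
In case (b) we have $D\geq6,8,10,12$ respectively, and all four are positive. In case (c) we have $D=4,6,8,10$, and the same is true. Sylvester's criterion completes the proof.
\end{proof}

\subsection*{Separation of variables}
On the cylinder, $H$ is a family of trace-free symmetric tensors on $S^{n-1}$, depending on $t$, and $\dot H=\partial_tH$. Let $\mathcal R$ be twice the trace-free part of the linearized Ricci endomorphism of $S^{n-1}$. Let $\Pi$ denote the part of a tensor which is tangential and trace-free. The Gauss equation and the conformal transformation laws give
\begin{align}
2w^2\,\Pi\Ro{}'(H)&=-\ddot H+(n-2)\tau\dot H+\mathcal RH-2(n-2)\Pi\nabla^2_{S^{n-1}}\varphi_H,\label{ric}\\
2w^2\,\Pi W'(H)(\nu,\cdot,\nu,\cdot)&=-\tfrac1{n-2}\big((n-3)\ddot H+\mathcal RH\big),\label{weyl}\\
2(n-1)w^2J'(H)&=\dv\dv_{S^{n-1}}H,\notag
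\end{align}
where $\nu$ is the unit radial vector and tensors are viewed as endomorphisms.

Trace-free symmetric tensors on $S^{n-1}$ split into inequivalent irreducible representations of $O(n)$, of three types.
\begin{itemize}
\item \emph{Tensor type.} $T$ is divergence-free, and $\mathcal RT=(\nabla^*\nabla+2)T=\mu T$ with $\mu>0$.
\item \emph{Vector type.} $T=\mathcal L_Vg_{S^{n-1}}$ with $\dv V=0$. Then $\mathcal RT=0$ and $\dv\dv T=0$. We put $\mu=0$.
\item \emph{Scalar type.} $T=(\nabla^2Y)^\circ$, with $Y$ a spherical harmonic of degree $l\geq2$. We put $\mu=l(l+n-2)$ and $\kappa=\mu/(n-1)<l^2$. Then
\[
\mathcal RT=-(n-3)\kappa T,\qquad\dv\dv T=(n-1)(n-2)\kappa(\kappa-1)Y .
\]
\end{itemize}
By Schur's lemma it suffices to treat $H=a(t)T$ with $T$ of unit $L^2$ norm, where $a$ is a combination of the functions $e^{dt}$. The antipodal map shows that, for given $T$, all $d$ have the same parity.

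The elements of $\mathcal V_2$ are the tensors $W_{ikjl}z^kz^l$ with $W$ an algebraic Weyl tensor. They form one representation of tensor type, with $\mu=2n$, which we call \emph{exceptional}. For all other $T$ we have $d\geq3$. In the scalar type $d\geq l+2$, because $\partial_i\partial_jH^d_{ij}$ is a polynomial of degree $d-2$.

In the tensor and vector types $J'(H)=0$, and we take $\varphi_H=0$. Writing $\mathcal Y(H)=2\int\langle\Ro{}'(H),\dot H\rangle dV_{g_S}$, we get from \eqref{ric}
\begin{equation}\label{Y1}
\mathcal Y(H)=\int w^{n-2}(a'a''+\mu aa')\,dt=\frac{n-2}2\int\tau w^{n-2}(a'^2+\mu a^2)\,dt .
\end{equation}

\subsection*{The scalar type}
Let $d\leq\gamma$ be the top degree of $a$. Put
\[
\mu_1=\mu+n-3=(l+1)(l+n-3),\qquad\mathcal M\xi=-\xi''+(n-4)\tau\xi'+\mu_1\xi .
\]
We have
\[
-2\cosh t\,\mathcal Me^{et}=\big(e(e+n-4)-\mu_1\big)e^{(e-1)t}+\big(e(e-n+4)-\mu_1\big)e^{(e+1)t}.
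\]
The first coefficient vanishes for $e=l+1$, and the second is negative for $0<e<n-4$. So there is a unique combination $\xi$ of $e^{(l+1)t},e^{(l+3)t},\dots,e^{(d-1)t}$ with
\begin{equation}\label{xi}
a''-\kappa a=-\cosh t\,\mathcal M\xi .
\end{equation}
Solve $\zeta'=\xi$ and $\eta''-\kappa\eta=\zeta\cosh t$ term by term. The function
\[
\xi\cosh t-(n-2)\zeta\sinh t-(n-2)(\kappa-1)\eta'
\]
also satisfies \eqref{xi}. It is a combination of exponentials with exponents at least $l>\sqrt\kappa$, so it equals $a$. With $v=\tau\eta-\eta'$, direct differentiation gives
\begin{gather}
-v''+(n-2)\tau v'+(\mu-nw^2)v=a,\label{v1}\\
w^{n-2}\big[-a''+(n-2)\tau a'-(n-3)\kappa a+(n-2)^2\kappa(\kappa-1)v\big]=-(\partial_t^2-\kappa)(w^{n-3}\xi).\label{v2}
\end{gather}
By \eqref{v1}, the function $\varphi_H=-\frac12(n-2)\kappa(\kappa-1)\,vY$ solves $\mathcal L\varphi_H=-J'(H)$. It is $|z|^lY$ times a smooth function of $|z|^2$. For each $H^d$ it is $O(s^d)$, with the corresponding bounds on derivatives. This proves \eqref{phiH}.

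The bracket in \eqref{v2} is the coefficient of $T$ on the right side of \eqref{ric}. Using \eqref{xi} and integrating by parts,
\begin{align}
\mathcal Y(H)&=-\int w^{n-3}\xi\,(a''-\kappa a)'\,dt=\int w^{n-4}\big((n-3)\tau\xi-\xi'\big)\mathcal M\xi\,dt\notag\\
&=\frac{n-2}2\int\tau\Big(w^{n-4}(\xi'^2+\mu_1\xi^2)+(n-3)w^{n-2}\xi^2\Big)dt .\label{Y2}
\end{align}

\subsection*{Degrees below $\gamma$}
Suppose $H\neq0$ has only degrees $d<\gamma$. Then
\[
\mathcal P_\infty(H)=\gamma\int\tau|W'(H)|^2dV_{g_S}+\frac{(n-3)(n-4)}2\mathcal Y(H).
\]
At each point of $S^{n-1}$, every component of $w^2W'(H)$ in an orthonormal frame is a combination of the same exponentials as $a$. So the first term is an integral of expressions $\int\tau w^{n-4}f^2dt$.

If $H$ has a single degree, then $\mathcal P_\infty(H)>0$ by \eqref{Y1}, \eqref{Y2} and Lemma \ref{squares}(a). Since $H^2$ and $H^3$ have opposite parity, this proves Proposition \ref{positive}(ii).

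Now let $n\leq26$, so that $d\leq10$. If $T$ is not exceptional, at most four degrees occur, and all exponents in $a$ and $\xi$ are at least $3$. Hence $\mathcal P_\infty(H)>0$ by Lemma \ref{squares}(b). If $T$ is exceptional and $n\leq21$, the same follows from Lemma \ref{squares}(c).

It remains to treat the exceptional type for $22\leq n\leq26$. Then $H$ is a trace-free and divergence-free tensor on $S^n$ of class $W^{2,2}$. The operator $\Delta_E=\nabla^*\nabla+2$ of $S^n$ acts by
\[
\Delta_E(aT)=w^{-2}\big(-a''+(n-2)\tau a'+2na\big)T,\qquad\Delta_EH=2\Ro{}'(H).
\]
For such tensors, the second variation of the Weyl functional at the round metric is
\[
\int|W'(H)|^2=\frac{n-3}{n-2}\int\langle\Delta_EH,(\Delta_E+n-2)H\rangle .
\]
Also $\gamma\int\tau|W'(H)|^2=\int\langle W'(H),W'(\dot H)\rangle$, by integration by parts in $t$. Hence
\[
\mathcal P_\infty(H)=\frac{n-3}{n-2}\int\Big\langle\Delta_EH,\Big(\Delta_E+\frac{(n-2)^2}2\Big)\dot H\Big\rangle dV_{g_S}.
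\]
The integral $\int w^{n-4}e^{2kt}dt$ is a constant multiple of $\Gamma(\gamma+k)\Gamma(\gamma-k)$. Inserting a factor $\tau$ or $\tau^2$ multiplies it by
\[
\frac{2k}{n-4}\qquad\text{or}\qquad\frac{4k^2+n-4}{(n-3)(n-4)},
\]
respectively. So in the basis $e^{2it}T$, $1\leq i<\gamma/2$, the form $\mathcal P_\infty$ is a positive multiple of the matrix
\[
M_{ij}=(i+j)\,\Gamma(\gamma+i+j)\,\Gamma(\gamma-i-j)\,C_{ij},
\]
where
\begin{align*}
C_{ij}={}&4(n-3)i^2j^2+ij\Big(\frac{n^3+2n^2-12n-8}2-2(n-2)(i+j)^2\Big)\\
&-n(n-4)(i+j)^2+\frac{n(n^3-4n^2+8n-16)}4 .
\end{align*}
Up to a common positive factor the entries are rational, and the diagonal entries are positive. Let $D_k$ be the leading principal minors. Gaussian elimination gives the following rounded values of $D_k/(D_{k-1}M_{kk})$.
\[
\begin{array}{c|llll}
n&k=2&k=3&k=4&k=5\\\hline
22&0.195&0.117&0.267&\\
23&0.179&0.0918&0.159&\\
24&0.164&0.0723&0.0959&\\
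25&0.150&0.0565&0.0538&0.357\\
26&0.138&0.0435&0.0220&0.00149
\end{array}
\]
In the closest case, $n=26$, the matrix is a positive multiple of
\[
\begin{pmatrix}
1344&3465&9600&30600&117504\\
3465&10365&35300&143820&736848\\
9600&35300&152960&825860&5966592\\
30600&143820&825860&6275448&71477316\\
117504&736848&5966592&71477316&1702339200
\end{pmatrix}.
\]
Its pivots are $1344$ and, to five digits, $1431.8$, $6652.3$, $1.3802\cdot10^5$ and $2.5359\cdot10^6$. Thus $\mathcal P_\infty$ is positive definite on degrees below $\gamma$ for all $n\leq26$. For $n=27$ the same computation gives $0.127$, $0.0324$ and $-0.0062$ for $k=2,3,4$, so the form is indefinite.

\subsection*{The degree $\gamma$}
By \eqref{weyl}, $W'(H^\gamma)=0$ implies $H^\gamma=0$. Indeed, the factor $(n-3)d^2+\mu$ is positive in the tensor and vector types, and $d^2-\kappa$ is positive in the scalar type. Hence, for large $r$,
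\[
\int_{|z|<r}\tau|W'(H^\gamma)|^2dV_{g_S}\geq c\,|H^\gamma|^2\log r .
\]
All other terms of $\mathcal P_r(H)$ which involve $H^\gamma$ are $O(|H^\gamma|\sum_d|H^d|)$. They are absorbed for large $r$ by this term and by the positive form on the lower degrees. This proves Proposition \ref{positive}(i). \qed

\end{document}
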